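# Two axioms for prismatic cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the cohomology theories of algebras over a ring $A$ whose coefficient ring $\Lambda$ is Noetherian with $p$ nilpotent. We assume only the Künneth formula and the formula for the cohomology of $\mathbf P^1$. These theories are exactly the $\Lambda$-points of the syntomification $A^{\rm Syn}$ of Drinfeld and Bhatt–Lurie. In particular, every deformation of de Rham cohomology is prismatic. As an application, the de Rham complex that Devalapurkar and Misterka attach to a formal group law does not define a cohomology theory at any finite height $h\ge2$.

## 1. Introduction

Fix a prime $p$. Devalapurkar and Misterka [DM], following Raksit, attach a deformation of the de Rham complex to any formal group law. They ask whether it is a cohomology theory, as it is for the multiplicative law, which gives $q$-de Rham cohomology [BS]. The underlying question is which $p$-adic cohomology theories exist at all.

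Drinfeld [Dr, §§1.5–1.6] suggested thinking of the stacks $\mathbf Z_p^{\Delta}\subset\mathbf Z_p^{\rm Syn}$, which are defined by explicit Witt vector constructions, as parametrizing such theories. We prove that $\mathbf Z_p^{\rm Syn}$ parametrizes all theories that satisfy two axioms.

Let $A$ be a commutative ring and $\Lambda$ a commutative ring in which $p$ is nilpotent. Let ${\rm Poly}_A$ be the category of finitely generated polynomial $A$-algebras, and ${\rm CAlg}_\Lambda$ the $\infty$-category of $E_\infty$-$\Lambda$-algebras. We extend any functor $E:{\rm Poly}_A\to{\rm CAlg}_\Lambda$ to all animated $A$-algebras by left Kan extension, as for derived de Rham cohomology, and put
$$E(\mathbf P^1)=E(A[X])\times_{E(A[X^{\pm1}])}E(A[X^{-1}]).$$

**Definition.** The functor $E$ is a *cohomology theory* if:

* **(K)** it preserves finite coproducts, that is, $E(A)=\Lambda$ and $E(P\otimes_AP')=E(P)\otimes_\Lambda E(P')$;
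* **(P)** the cofibre of $\Lambda\to E(\mathbf P^1)$ is $L[-2]$ for an invertible $\Lambda$-module $L$.

Let ${\rm Coh}_A(\Lambda)$ be the $\infty$-groupoid of cohomology theories. We assume no descent, filtration, Frobenius, boundedness, or comparison with a known theory.

**Theorem A.** *For every ring $A$ and every Noetherian ring $\Lambda$ in which $p$ is nilpotent, taking cohomology of ring stacks gives an equivalence*
$$A^{\rm Syn}(\Lambda)\xrightarrow{\ \sim\ }{\rm Coh}_A(\Lambda).$$

**Corollary B.**

1. *For $A=\mathbf Z$ and $\Lambda$ an algebraically closed field of characteristic $p$, there are exactly two theories up to isomorphism: de Rham cohomology and Hodge cohomology.*
2. *Let $(\Lambda,\mathfrak m,k)$ be Artinian local, with $k$ of characteristic $p$. The deformations to $\Lambda$ of the de Rham functor ${\rm Poly}_{\mathbf Z}\to{\rm CAlg}_k$ form the quotient groupoid $(p+W(\mathfrak m))/(1+W(\mathfrak m))$. After a faithfully flat extension of $\Lambda$, each is a specialization of $q$-de Rham cohomology.*
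3. *Let $A$ be perfectoid and $\Lambda$ as in Theorem A. The theories whose geometric fibres restrict on ${\rm Poly}_{\mathbf Z}$ to de Rham cohomology correspond to the continuous homomorphisms $A_{\inf}(A)\to\Lambda$. They have no nontrivial automorphisms.*

Part (3) characterizes $A_{\inf}$-cohomology as the universal deformation of de Rham cohomology.

Now let $F$ be a formal group law over a ring $R$, and put $\langle n\rangle_F=[n]_F(t)/t$. The complex studied in [DM] is
$$F\Omega=\big(R[[t]][X]\to R[[t]][X]\,dX\big),\qquad X^n\mapsto\langle n\rangle_FX^{n-1}dX .$$
Modulo $t$ it is the de Rham complex. An *$F$-de Rham cohomology* is a functor $\Phi:{\rm Poly}_R\to{\rm CAlg}_{R[[t]]}$ such that $\Phi(R[X_1,\dots,X_n])\simeq F\Omega^{\otimes n}$ as complexes and $\Phi/t$ is the de Rham functor. Its existence is the conjecture of [DM, §4.3], which its authors expected to fail. The condition on $\Phi/t$ is not spelled out there; we read it as part of the conjecture.

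**Theorem C.** *If $F$ has finite height $h\ge2$ at some residue field of $R$ of characteristic $p$, then no $F$-de Rham cohomology exists, even after $(p,t)$-completion. For $R=W(\overline{\mathbf F}_p)$, a $(p,t)$-complete one exists if and only if the height is $1$ or $\infty$.*

### Previous results

Bhatt, Lurie and Mathew [BLM, Theorem 10.1.2] characterized crystalline cohomology as the unique deformation to $\mathbf Z_p$ of the de Rham functor on smooth $\mathbf F_p$-algebras. Mondal [Mo] extended this to Artinian coefficient rings; this corresponds to $A=\mathbf F_p$ in Corollary B(3). Li and Mondal [LiM] computed the endomorphisms of the de Rham functor.

The strongest earlier result I know is due to Lahoti and Manam [LaM]. Answering a question of Drinfeld, they proved that $A^{\rm Syn}$ embeds fully faithfully in the stack of $A$-algebra stacks. They also showed that an $A$-algebra stack lies in the image if its multiplicative monoid stack comes from a point of $A^{\rm Syn}$.

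These results all start from a theory, or a monoid stack, already known to be of prismatic origin. The new content of Theorem A is that (K) and (P) alone force this. We use the full faithfulness theorem of [LaM], but not their description of the image. The idea of studying ring stacks through perfections and Teichmüller gradings comes from [Mo] and [LaM]. I do not know whether the Noetherian hypothesis can be removed.

### Outline

Over a field, a Hopf algebra argument determines the cohomology of $\mathbf A^1$ (§3). After some graded algebra (§4), we check that points of $\mathbf Z_p^{\rm Syn}$ give theories (§5). For an arbitrary theory we then construct a weight grading (§6). The expansion of $d\log(1-X)$ shows that its weight spaces are perfect (§7). Finally, a cofreeness argument produces a presentation by Witt vectors (§8).

## 2. Conventions and quoted results

Degrees are cohomological and tensor products are derived. A *fibre* is a base change to a residue field of $\Lambda$. We often use the following fact [Ne, Lemma 2.12].

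**(F)** Over a Noetherian ring, a map of possibly unbounded complexes that is an equivalence on all fibres is an equivalence.

For $Q\in{\rm CAlg}_\Lambda$, let ${\rm Spec}\,Q$ be the functor that $Q$ corepresents on ${\rm CAlg}_\Lambda$. Its restriction to discrete algebras is an fpqc sheaf, and $R\Gamma$ refers to this restriction. An action of a diagonalizable group on ${\rm Spec}\,Q$ is the same as a grading of $Q$ by *weights*. A graded algebra or coalgebra is *connected* if its weights are $\ge0$ and its weight zero part is $\Lambda$.

A *ring stack* $\mathcal X$ is an fpqc sheaf of animated rings on discrete $\Lambda$-algebras. It gives a functor $E_{\mathcal X}(P)=R\Gamma({\rm Hom}(P,\mathcal X),\mathcal O)$ on ${\rm Poly}_{\mathbf Z}$. A *quasi-ideal* in a ring scheme $\mathcal Q$ is a module map $d:N\to\mathcal Q$ with $d(a)b=d(b)a$. Its cone $\mathcal Q/N$ is a ring stack. Every epimorphism from $\mathcal Q$ to a $1$-truncated ring stack $\mathcal X$ arises in this way, with $N=\mathcal Q\times_{\mathcal X}0$ [Dr, §1.3].

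### Witt vectors

Let $W$ be the ring scheme of $p$-typical Witt vectors, with Frobenius $F$ and Verschiebung $V$. The Teichmüller action grades $\mathcal O(W)=\Lambda[a_0,a_1,\dots]$, with $a_i$ of weight $p^i$. We use three standard facts.

**(W1)** The map $F$ is faithfully flat. Its kernel is $\mathbf G_a^\sharp$, whose coordinate ring is the divided power algebra on $a_0$. There is an isomorphism $W/p\simeq\mathbf G_a/\mathbf G_a^\sharp$, and this ring stack gives de Rham cohomology. The cone of $0:\mathbf G_a^\sharp\to\mathbf G_a$ gives Hodge cohomology. See [Dr, §3] and [Bh, §2].

**(W2)** The graded Hopf algebra $\mathcal O(W)$ is isomorphic to its weightwise dual, and this duality exchanges $F$ and $V$. This is due to Cartier; see [LaM, §1.2].

**(W3)** Let $Q$ be a derived $p$-complete animated ring. Then $Q^\flat=\lim_{a\mapsto a^p}Q$ is discrete and equals the inverse limit perfection of $\pi_0(Q)/p$. There is a natural ring map $\theta:W(Q^\flat)\to Q$ such that $\theta\circ[\,\cdot\,]$ is the projection $Q^\flat\to Q$. If $Q$ is discrete and $p$ is nilpotent in it, then $W(Q^\flat)=\lim_FW(Q)$, compatibly with Teichmüller elements. See [BMS, §3.1] and [LaM, §1].

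We write $\mathbf G_a^\flat={\rm Spec}\,\Lambda[y^{1/p^\infty}]$ for the ring scheme $S\mapsto S^\flat$.

### The syntomification

See [Dr] and [Bh, §§5–6]. A *Cartier–Witt divisor* is a map $I\to W$ of $W$-module schemes which is locally multiplication $W\to W$ by a Witt vector $\xi$ with $\xi_0$ nilpotent and $\xi_1$ a unit. These form the stack $\mathbf Z_p^\Delta$.

A *filtered Cartier–Witt divisor* is a map $d:M\to W$ of affine $W$-module schemes of the following kind. The module $M$ is an extension of $F_*I$ by a line bundle twist of $\mathbf G_a^\sharp$, and the induced map $F_*I\to F_*W$ comes from a Cartier–Witt divisor. Such a $d$ is a quasi-ideal. These maps form the stack $\mathbf Z_p^{\mathcal N}$.

Gluing two disjoint open copies of $\mathbf Z_p^\Delta$ in $\mathbf Z_p^{\mathcal N}$ gives the fpqc stack $\mathbf Z_p^{\rm Syn}$. It has $\mathbf Z_p^{\mathcal N}$ as an étale cover and $\mathbf Z_p^\Delta$ as an open substack. The ring stack $W/M$ descends to it, and restricts to $W/I$ on $\mathbf Z_p^\Delta$. Write $\mathcal X_\sigma$ for the ring stack at a point $\sigma$. A point of $A^{\rm Syn}(\Lambda)$ is a point $\sigma\in\mathbf Z_p^{\rm Syn}(\Lambda)$ together with a ring map $A\to\mathcal X_\sigma(\Lambda)$.

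**Theorem 2.1** ([LaM]). *Over every ring in which $p$ is nilpotent, $\sigma\mapsto\mathcal X_\sigma$ is a fully faithful functor to the groupoid of ring stacks.*

### Reduction to $A=\mathbf Z$

By (K), the extension of $E$ to animated algebras preserves all colimits. It therefore has a right adjoint $\mathcal R$, from ${\rm CAlg}_\Lambda$ to animated $A$-algebras. Since $\Lambda$ is initial in ${\rm CAlg}_\Lambda$, a theory over $A$ is the same as a theory over $\mathbf Z$ together with a ring map $A\to\mathcal R(\Lambda)$. We will identify $\mathcal R$ with $\mathcal X_\sigma$ on discrete algebras, so it suffices to treat $A=\mathbf Z$.

From now on $A=\mathbf Z$, the ring $\Lambda$ is Noetherian, and
$$D=E(\mathbf Z[X]),\qquad C=E(\mathbf Z[X^{\pm1}]),\qquad B=E(\mathbf Z[X^{1/p^\infty}]).$$
Thus $\mathcal R={\rm Spec}\,D$ and $\mathcal R^\times={\rm Spec}\,C$. Addition and multiplication give coproducts $\Delta^+,\Delta^\times$ on $D$, with counits $\varepsilon_0,\varepsilon_1$. Let $\mathcal R^{\rm cl}$ be the ring stack obtained by restricting $\mathcal R$ to discrete algebras. For any ring stack $\mathcal X$,
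$${\rm Map}(\mathcal X,\mathcal R^{\rm cl})={\rm Map}(E,E_{\mathcal X}).\tag{2.2}$$

## 3. Theories over a field

**Proposition 3.1.** *Let $E$ be a theory with coefficients in a field $\kappa$. Then*
$$H^*(D)=\kappa[x]\oplus\kappa[x]\,\omega,\qquad H^*(C)=H^*(D)[1/x],$$
*where $x$ has degree $0$ and $\omega$ has degree $1$. Both are primitive for $\Delta^+$. For $\Delta^\times$, the class $x$ is grouplike and $\eta=\omega/x$ is primitive.*

*Proof.* First let $\kappa$ be algebraically closed, and put $H=H^*(D)$.

*Step 1: components.* Under $\Delta^\times$, the coalgebra $H$ is a union of finite-dimensional graded-cocommutative coalgebras. Their duals are products of local algebras with residue field $\kappa$. Hence $H=\bigoplus_{g\in\Pi}H_g$, where $\Pi\subset H^0$ is the monoid of grouplike elements and $H_g$ is the irreducible component containing $g$. We have $H_gH_{g'}\subset H_{gg'}$.

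The identity $0\cdot a=0$ says that $\varepsilon_0$ is an idempotent of the dual algebra, and that the corresponding projector on $H$ has image $\kappa\cdot1$. So $H_1=\kappa$ and $\ker\varepsilon_0=\bigoplus_{g\ne1}H_g$. In particular, $\Pi_+=\Pi\setminus\{1\}$ is closed under multiplication.

*Step 2: units.* The bialgebra $H[\Pi^{-1}]$ equals $\bigoplus_{\chi\in\Xi}\chi U$. Here $\Xi$ is the group generated by the image of $\Pi$, and $U$ is the irreducible component of $1$. An irreducible bialgebra has an antipode, so $H[\Pi^{-1}]$ is a Hopf algebra.

The subfunctor ${\rm Spec}\,D[\Pi^{-1}]$ of $\mathcal R$ is a submonoid containing $\mathcal R^\times$. Its shear map $(a,b)\mapsto(a,ab)$ is an isomorphism on cohomology, hence an equivalence. So this submonoid equals $\mathcal R^\times$, and $H^*(C)=H[\Pi^{-1}]$.

*Step 3: the projective line.* Consider the Mayer–Vietoris map
$$\alpha:\bigoplus_{g\in\Pi_+}H_g\ \oplus\bigoplus_{g\in\Pi_+}H_g\longrightarrow H^*(C)/\kappa .$$
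It sends the first copy of $H_g$ to $gU$. It sends the second to $g^{-1}U$, through the antipode. By (P), $\dim\ker\alpha+\dim{\rm coker}\,\alpha=1$, and the exceptional class lies either in the kernel in degree $2$ or in the cokernel in degree $1$.

In particular $\alpha$ is bijective in degree $0$. It follows that $\Pi$ embeds in $\Xi$ and that $\Xi=\Pi_+\sqcup\{1\}\sqcup\Pi_+^{-1}$. So $\Xi$ is a totally ordered group.

Now $\alpha$ is the direct sum of $0\to U/\kappa$ and of two copies of each map $H_g\to gU$, for $g\in\Pi_+$. The dimension count forces each of the latter to be an isomorphism. Therefore $U=\kappa\oplus\kappa\eta$, with $\eta$ of degree $1$ and necessarily primitive. Thus $H^0=\kappa[\Pi]$ is a domain, and $H^1=J\eta$, where $J=\kappa[\Pi_+]$ is the kernel of $\varepsilon_0$ on $H^0$. There is no other cohomology. Also $J\ne0$, since otherwise $U=H=\kappa$.

*Step 4: addition.* Under $\Delta^+$, the ring $H^0$ is a Hopf algebra and $H^1$ is a Hopf module over it. Hopf modules are free, so the ideal $J$ is principal, and $J\neq J^2$. Hence some $x\in\Pi_+$ is not a product of two elements of $\Pi_+$. It must be the least element of $\Pi_+$, so $J=(x)$.

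The distributive law says that $\Delta^+$ is homogeneous for the $\Pi$-grading. By minimality of $x$, the elements $x$ and $\omega=x\eta$ of $H_x$ are primitive for $\Delta^+$. So $x:{\rm Spec}\,H^0\to\mathbf G_a$ is a homomorphism of affine group schemes with trivial kernel. It is therefore a closed immersion. The powers of $x$ are linearly independent, so $H^0=\kappa[x]$.

Finally let $\kappa$ be arbitrary. Over any ring $S$, the only grouplike element generating the algebra $S[x]$ is $x$. So $x$ descends from $\bar\kappa$ to $\kappa$. The grading and the line spanned by $\omega$ then descend too. ∎

We record a consequence over general $\Lambda$. Suppose that $E$ satisfies (K) and its fibres satisfy (P). Suppose also that $D\to C$ is graded, with $x$ and $\omega$ of the same positive weight on each fibre. Then (F) shows that $D$ is connected and that
$$D_w\simeq C_w\ \ (w>0),\qquad {\rm cofib}(\Lambda\to C_0)[-1]\simeq{\rm cofib}(\Lambda\to E(\mathbf P^1)).\tag{3.2}$$
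The last map is the Mayer–Vietoris boundary.

## 4. Three lemmas on graded objects

Call a connected $\mathbf N$-graded $E_\infty$-$\Lambda$-algebra $D$ *standard* if each $D_w$ is perfect and each fibre has cohomology ring $\kappa[x]\oplus\kappa[x]\omega$. Here $x,\omega$ are required to have degrees $0,1$ and the same positive weight, which may depend on the fibre.

**Lemma 4.1.** *Let $D$ be standard. Let $Q$ be $\mathcal O(W)$, or $\Lambda[y]$ with $y$ of weight one. Let $D\to Q$ be a graded map under which $x$ has nonzero image on each fibre.*

1. *The algebra $\bar Q=\Lambda\otimes_DQ$ is discrete, and finite projective in each weight.*
2. *For every map $D\to S$ with $S$ discrete, $S\otimes_DQ$ is discrete and faithfully flat over $S$.*
3. *The map $D^{\otimes m}\to R\Gamma(({\rm Spec}\,D)^m,\mathcal O)$ is an equivalence for all $m$.*

*In particular, on discrete algebras, ${\rm Spec}\,D$ is the quotient of ${\rm Spec}\,Q$ by a flat affine groupoid, so it is $1$-truncated.*

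*Proof.* (1) The normalized bar construction is finite in each weight, so $\bar Q_w$ is perfect. On a fibre, $Q$ is torsion-free over $\kappa[x]$, hence flat. Thus ${\rm Tor}_i^{H^*(D)}(\kappa,Q)$ is a copy of $Q/x$ in internal degree $i$. All these groups contribute to total degree zero, which proves (1).

(2) By adjunction, $D\to S$ is the specialization at $\lambda=1$ of a graded map $D\to S[\lambda]$, with $\lambda$ of weight one. Put $Q'=S[\lambda]\otimes_DQ$. There are cofibre sequences
$$Q'_{w-1}\xrightarrow{\lambda}Q'_w\to S\otimes\bar Q_w,$$
and they split by (1) and induction. So $S\otimes_DQ={\rm colim}_wQ'_w$ is a projective $S$-module with $Q'_0=S$ as a summand.

(3) By (2), the right side is the totalization of the Čech conerve of $D^{\otimes m}\to Q^{\otimes m}$. Its terms are discrete, so we can totalize weight by weight. Let $I={\rm fib}(D^{\otimes m}\to Q^{\otimes m})$, which has weights $\geq1$. The map from $D^{\otimes m}$ to the $j$-th partial totalization has homotopy fibre $I^{\otimes(j+1)}$, with tensor product over $D^{\otimes m}$. This has weights $>j$. ∎

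**Lemma 4.2.** *Let $N\to W$ be a graded homomorphism of commutative affine group schemes, with $\mathcal O(N)$ connected, $\mathbf N$-graded and weightwise finite projective. Then $R\Gamma(W/N,\mathcal O)$ is weightwise perfect, commutes with base change, and satisfies the Künneth formula.*

*A map $N'\to N$ of such objects over $W$ is an isomorphism on coordinate rings in weights $\le w$ if and only if $R\Gamma(W/N,\mathcal O)\to R\Gamma(W/N',\mathcal O)$ is an equivalence in weights $\le w$.*

*Proof.* Use the normalized cobar complex $\mathcal O(W)\otimes\mathcal O(N)_{>0}^{\otimes\bullet}$. In each weight it is a bounded complex of finite projective modules, which gives the first assertions.

Suppose $\mathcal O(N)\to\mathcal O(N')$ is bijective in weights $<w$. In weight $w$, the map of cobar complexes is then bijective except on the single summand $\mathcal O(N)_w\to\mathcal O(N')_w$ in degree one. Induct on $w$. ∎

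Let $Y$ be a free $\Lambda$-module with a homogeneous basis of positive weights in $\mathbf Z[1/p]$. Let $\Gamma(Y)=\bigoplus_m(Y^{\otimes m})^{\Sigma_m}$ be the coalgebra of symmetric tensors, under deconcatenation. Its formation commutes with base change.

**Lemma 4.3.** *Over any ring, let $Q$ be a discrete flat connected $\mathbf Z[1/p]$-graded cocommutative coalgebra. Projection to $Y$ identifies graded coalgebra maps $Q\to\Gamma(Y)$ with graded linear maps $Q\to Y$.*

*Proof.* The tensor coalgebra is cofree among conilpotent coalgebras, and cocommutativity forces a map into it to land in symmetric tensors. So it suffices to show that $Q$ is conilpotent.

Let $f$ have weight $w$. Suppose an iterated coproduct of $f$ has a nonzero component of weights $(w_1,\dots,w_m)$, all positive. By coassociativity, $\Delta f$ has a nonzero component with first weight $w_1+\dots+w_i$ for each $i<m$. Since $\Delta f$ has finitely many components, $m$ is bounded. ∎

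The coalgebra $\mathcal O(\mathbf G_a^\sharp)$ is $\Gamma(\Lambda a_0)$. So, for $N$ as in Lemma 4.2,
$$\{\text{graded homomorphisms }\mathbf G_a^\sharp\to N\}={\rm Hom}(\mathcal O(N)_1,\Lambda).\tag{4.4}$$
Indeed, the coalgebra map given by Lemma 4.3 is multiplicative, because the two resulting coalgebra maps out of $\mathcal O(N)\otimes\mathcal O(N)$ agree in weight one. This too holds over any base ring.

## 5. Points of the syntomification give theories

For a scalar $u$, put
$$M_u=(W\oplus\mathbf G_a^\sharp)/\{(g,-ug):g\in\mathbf G_a^\sharp\}.$$
This is an extension of $F_*W$ by $\mathbf G_a^\sharp$. It is the module used in the usual charts of $\mathbf Z_p^{\mathcal N}$ [Bh, §5].

**Proposition 5.1.** *Let $\sigma\in\mathbf Z_p^{\rm Syn}(\Lambda)$ and $\mathcal X=\mathcal X_\sigma$. Then $E=E_{\mathcal X}$ is a cohomology theory, its formation commutes with base change, and $\mathcal X\simeq\mathcal R^{\rm cl}$.*

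*If $\sigma$ comes from a filtered Cartier–Witt divisor, then $D$ is standard for the Teichmüller grading. On each fibre, $x$ and $\omega$ then have weight $1$ or $p$.*

*Proof.* The claims are étale local, so let $\mathcal X=W/M$. The ring $\mathcal O(M)$ is flat over $\mathcal O(F_*I)$. It therefore has a filtration, finite in each weight, whose associated graded is locally $\mathcal O(F_*W)\otimes\mathcal O(\mathbf G_a^\sharp)$. This remark applies over any base ring. So Lemma 4.2 applies, and gives (K) and base change.

Over an algebraically closed field $k$ we have $(I\to W)=(W\xrightarrow pW)$. Lift the generator of $F_*I$ to $m\in M(k)$. Then $d(m)=p$, since $F$ is injective on $W(k)$. By (4.4), the element $m$ identifies $M$ with some $M_u$, and $d$ acts on $\mathbf G_a^\sharp$ by a scalar $t$. There are two cases.

* If $u\ne0$, then $\mathcal X=W/p$.
* If $u=0$, then $M=F_*W\oplus\mathbf G_a^\sharp$ and $d=(V,t)$. So $\mathcal X$ is the cone of $t:\mathbf G_a^\sharp\to\mathbf G_a$.

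By (W1), every geometric fibre of $E$ is de Rham or Hodge cohomology. On smooth algebras these agree with their left Kan extensions, by the Cartier isomorphism in the de Rham case. So the fibres satisfy (P).

The ring map $W\to\mathcal R$ makes $\mathbf G_m$ act on $\mathcal R$ and $\mathcal R^\times$, which grades $D$ and $C$. By Proposition 3.1, $x$ and $\omega$ have the same positive weight on each fibre. So $D$ is standard.

Over $\Lambda_{\rm red}$, the additive function $a_0^p$ on $W$ vanishes on $d(M)$. It defines a class of weight $p$ in $H^0(D\otimes\Lambda_{\rm red})$. On each fibre this class is a nonzero multiple of a power of $x$. Hence the weight of $x$ divides $p$, and the class is invertible in $C\otimes\Lambda_{\rm red}$.

Over $\Lambda_{\rm red}$ we therefore have $C_0\simeq C_p\simeq D_p$, which is perfect. Perfectness lifts along nilpotent thickenings. So ${\rm cofib}(\Lambda\to C_0)$ is perfect with fibres $\kappa[-1]$, and (3.2) gives (P).

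Lemma 4.1, applied to $D\to\mathcal O(W)$, gives $\mathcal R^{\rm cl}=W/N$ with $N$ as in Lemma 4.2. By Lemma 4.1(3), the map $W/M\to W/N$ is an equivalence on cohomology. So $M=N$ by Lemma 4.2. ∎

## 6. The Teichmüller coordinate

In §§6–8, $E$ is an arbitrary theory.

Consider the endomorphism $X_i\mapsto X_i-pX_{i+1}$ of $\mathbf Z[X_0,X_1,\dots]$. By Proposition 3.1, it induces the identity on the cohomology of each fibre of $E$. So $(r_i)\mapsto(r_i-pr_{i+1})$ is an automorphism of $\prod_{i\ge0}\mathcal R(S)$ for every $S\in{\rm CAlg}_\Lambda$. This says that $\mathcal R(S)$ is derived $p$-complete.

By (W3), $\mathcal R^\flat={\rm Spec}\,B$ is thus a functor to perfect rings, with a natural ring map $\theta:W(\mathcal R^\flat)\to\mathcal R$. In particular $B$ has coproducts $\Delta^+,\Delta^\times$.

On a fibre, $X\mapsto X^p$ sends $x$ to $x^p$, and $\omega=x\eta$ to $px^p\eta=0$. So $B\otimes\kappa=\kappa[x^{1/p^\infty}]$. The ring map $x:\mathcal R^{\rm cl}_\kappa\to\mathbf G_a$ identifies $\mathcal R^\flat_\kappa$ with $\mathbf G_a^\flat$.

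**Proposition 6.1.** *Étale locally on $\Lambda$, there is an isomorphism $B\simeq\Lambda[y^{1/p^\infty}]$ identifying $\mathcal R^\flat$ with the ring scheme $\mathbf G_a^\flat$.*

We call such a $y$ a *coordinate*. If $y$ is a coordinate, so is $y^{p^n}$ for every $n\in\mathbf Z$.

*Proof. Case 1: $\Lambda$ is Artinian local.* Here $B$ is flat, since its fibre is discrete. By (W3), ring maps out of $\Lambda[y^{1/p^\infty}]$ lift uniquely along nilpotent thickenings. So the isomorphism on the fibre lifts. By uniqueness, the lift respects the coproducts and counits.

*Case 2: $(\Lambda,\mathfrak m)$ is complete local.* By Case 1, the completion $\hat B=\lim_j B\otimes\Lambda/\mathfrak m^j$ is the completion of $\Lambda[y^{1/p^\infty}]$. For $v\in\mathbf N[1/p]$, let $\ell_v:B\to\hat B\to\Lambda$ extract the coefficient of $y^v$.

The space of $\Lambda$-linear maps $B\to\Lambda$ is the limit of the discrete spaces of maps $B\otimes\Lambda/\mathfrak m^j\to\Lambda/\mathfrak m^j$. Hence
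$$(\ell_v\otimes\ell_{v'})\Delta^\times=\delta_{vv'}\ell_v .$$
So the maps $e_v=(1\otimes\ell_v)\Delta^\times$ are orthogonal idempotents of $B$ in the derived category. Let $B_v$ be the corresponding summands.

Let $\mathfrak p$ be a prime with residue field $\kappa$, and let $\hat B_{(\mathfrak p)}$ be the $\mathfrak m$-adic completion of $(\Lambda/\mathfrak p)[y^{1/p^\infty}]$. There is a ring map
$$\kappa[x^{1/p^\infty}]=B\otimes\kappa\longrightarrow\hat B_{(\mathfrak p)}\otimes_{\Lambda/\mathfrak p}\kappa,$$
compatible with the counits and the completed coproducts. Elements of the target are determined by their coefficients.

The image of a grouplike element is nonzero, because its counit is $1$. Its coefficients are orthogonal idempotents of $\kappa$, so it is a monomial. Hence $x^v\mapsto y^{cv}$ for some fixed $c$. Additivity of $x$ gives $(y_1+y_2)^c=y_1^c+y_2^c$, so $c\in p^{\mathbf Z}$.

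It follows that $e_v\otimes\kappa$ is the projector onto the line spanned by $x^{v/c}$, and that these lines span $B\otimes\kappa$. By (F), the maps $\ell_v:B_v\to\Lambda$ and $\bigoplus_vB_v\to B$ are equivalences. So $B\to\hat B$ is an isomorphism onto $\Lambda[y^{1/p^\infty}]$. It respects the coproducts, since it does so modulo every $\mathfrak m^j$.

*Case 3: general $\Lambda$.* By Case 2 and faithful flatness, $B$ is discrete and flat. Let $\Lambda^h$ and $\hat\Lambda$ be the henselization and the completion at a prime, and let $y\in B\otimes\hat\Lambda$ be a coordinate. Choose $b\in B\otimes\Lambda^h$ with the same image as $y$ in the closed fibre.

Every element of a flat coalgebra over a Noetherian ring lies in a finitely generated subcomodule [Se, §1.5]. Choose such a subcomodule $N\ni b$ for $\Delta^\times$. Then $N\otimes\hat\Lambda$ is a graded submodule of $\hat\Lambda[y^{1/p^\infty}]$. Its weight one projector is a central idempotent of ${\rm End}_{\rm comod}(N)\otimes\hat\Lambda$.

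The centre of ${\rm End}_{\rm comod}(N)$ is finite over the henselian ring $\Lambda^h$, so this idempotent is defined over $\Lambda^h$. Applying it to $b$ gives a unit multiple of $y$. Dividing by the counit shows that $y\in B\otimes\Lambda^h$.

Spread $y$ out to an étale neighbourhood on which it is grouplike, and additive modulo $p$. Over each completed local ring of this neighbourhood, $y$ is then the $p^n$-th power of a coordinate, for some $n\in\mathbf Z$. So it has unique grouplike $p^j$-th roots there, and these remain unique after any base change. By flat descent they exist over the local rings, and by uniqueness they glue. The resulting map $\Lambda[y^{1/p^\infty}]\to B$ has the required properties, since it has them over all completed local rings. ∎

## 7. The weight spaces are perfect

Assume that a coordinate $y$ is given. The group $G=(\mathcal R^\flat)^\times={\rm Spec}\,\Lambda[y^{\pm1/p^\infty}]$ acts on $W(\mathcal R^\flat)$ by Teichmüller multiplication. Through $\theta$, it acts on $\mathcal R$ and $\mathcal R^\times$. So $D$ and $C$ are $\mathbf Z[1/p]$-graded.

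On the fibre at $\mathfrak p$, the map $D\to B$ sends $x$ to $y^{p^{n(\mathfrak p)}}$ for some integer $n(\mathfrak p)$. Both $x$ and $\omega$ have weight $p^{n(\mathfrak p)}$. So $D$ is connected. By (P) and (3.2) we have $C_0=\Lambda\oplus L[-1]$, split by $\varepsilon_1$. On each fibre, $L[-1]$ is spanned by $\eta$.

**Proposition 7.1.** *Every $D_w$ is perfect.*

*Proof.* Let $w>0$, and let $D_{\le w}$ be the quotient of the graded $E_\infty$-algebra $D$ by the weights $>w$. Put $D'=E(\mathbf Z[X,(1-X)^{-1}])$.

On each fibre, $X\mapsto1-X$ acts by $x\mapsto1-x$ and $\omega\mapsto-\omega$. So $D'$ is fibrewise obtained from $D$ by inverting $1-x$. Since $x$ is nilpotent in each fibre of $D_{\le w}$, the map $D_{\le w}\to D_{\le w}\otimes_DD'$ is an equivalence. The substitution $X\mapsto1-X$ thus gives algebra maps $C\to D'\to D_{\le w}$. On fibres,
$$\eta\longmapsto-\frac{\omega}{1-x}=-\sum_{j\ge1}x^j\eta .$$

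Restrict to $L[-1]$, take the weight $w$ component, and apply $\Delta^\times$. This defines a copairing
$$\gamma:L[-1]\to D_w\otimes D_w .$$
There is also a pairing $\beta:D_w\otimes D_w\to L[-1]$. To define it, map both factors to $C$, apply $X\mapsto X^{-1}$ to the second, multiply, and project to $L[-1]$.

A nonzero fibre of $D_w$ has a basis $x^j,x^j\eta$. On such a fibre,
$$\gamma(\eta)=-(x^j\eta\otimes x^j+x^j\otimes x^j\eta),\qquad\beta(x^j\eta\otimes x^j)=\eta=-\beta(x^j\otimes x^j\eta).$$
Both are nondegenerate. By (F), the composite
$$D_w\otimes L[-1]\xrightarrow{1\otimes\gamma}D_w\otimes D_w\otimes D_w\xrightarrow{\beta\otimes1}L[-1]\otimes D_w$$
is an equivalence.

Write $D_w$ as a filtered colimit of perfect complexes. Since $L[-1]$ is compact, $\gamma$ factors through $D_w\otimes P$ for one of these complexes $P$. The equivalence above then factors through $L[-1]\otimes P$. So $D_w$ is a retract of a perfect complex. ∎

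Fix a prime $\mathfrak p$. Replacing $y$ by $y^{p^{n(\mathfrak p)}}$, we arrange that $n(\mathfrak p)=0$. The set where $n<0$ is the support of the perfect complex $D_{1/p}$, so it is closed. Localize away from it. Then (F) shows that $D$ has only integer weights. We have proved:

**(7.2)** *Every prime has an étale neighbourhood $({\rm Spec}\,\Lambda,\mathfrak p)$ with a coordinate for which $D$ is standard and $n(\mathfrak p)=0$.*

## 8. The Witt vector presentation

We work in the situation of (7.2). The graded map $D\to B$ factors through the integer weight part $\Lambda[y]$, over which $B$ is free. So Lemma 4.1 applies. It shows that $\mathcal R^{\rm cl}$ is $1$-truncated, and that $\mathbf G_a^\flat\to\mathcal R^{\rm cl}$ is affine and faithfully flat.

Put $W^{\rm perf}=W(\mathbf G_a^\flat)=\lim_FW$. The projection $W^{\rm perf}\to W$ to the zeroth term is faithfully flat. Let $T$ be its kernel.

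**Proposition 8.1.** *The ring map $\theta:W^{\rm perf}\to\mathcal R^{\rm cl}$ factors through $W$. The resulting map identifies $\mathcal R^{\rm cl}$ with $W/M$, where $M$ is as in Lemma 4.2 and $\mathcal O(M)_1$ is invertible.*

*Proof.* The map $\theta$ is an epimorphism, because $\theta\circ[\,\cdot\,]$ is. So $\mathcal R^{\rm cl}$ is the cone of the quasi-ideal $d:K\to W^{\rm perf}$, where
$$K={\rm Spec}\big(\Lambda\otimes_D\mathcal O(W^{\rm perf})\big).$$
The map $(a,b)\mapsto(a-[b],b)$ identifies $W^{\rm perf}\times_{\mathcal R}\mathcal R^\flat$ with $K\times\mathcal R^\flat$, as functors on ${\rm CAlg}_\Lambda$. By Lemma 4.1(2), $\mathcal O(K)\otimes B$ is therefore discrete and flat. So $\mathcal O(K)$ is discrete and flat. Since $D$ has no weights strictly between $0$ and $1$,
$$d^*:\mathcal O(W^{\rm perf})\to\mathcal O(K)\ \text{ is bijective in weights }<1.\tag{8.2}$$

Next we describe the coalgebra $\mathcal O(T)$. We have $T=\lim_jW[F^j]$, where the weights on the $j$-th term are divided by $p^j$. By (W2), the weightwise dual of $\mathcal O(W[F^j])$ is
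$$\mathcal O(W/V^jW)=\Lambda[a_0,\dots,a_{j-1}],$$
with generators of weights $p^{-j},\dots,p^{-1}$. The transition maps are dual to the substitutions $a_0\mapsto0$, $a_{i+1}\mapsto a_i$. Hence $\mathcal O(T)\simeq\Gamma(Y)$ as a graded coalgebra, where $Y$ has one generator in each weight $p^{-1},p^{-2},\dots$. All these weights are less than $1$.

By (8.2) and Lemma 4.3, there is a unique graded coalgebra map $\iota^*:\mathcal O(K)\to\mathcal O(T)$ such that $\iota^*d^*$ is the restriction map. It is multiplicative in total weights $<1$, by (8.2). It is therefore multiplicative, by Lemma 4.3 applied to $\mathcal O(K)\otimes\mathcal O(K)$. So we get a homomorphism $\iota:T\to K$ lifting the inclusion $T\subset W^{\rm perf}$.

The map $\iota$ is $W^{\rm perf}$-linear. Indeed, for $a\in W^{\rm perf}(S)$, the graded homomorphisms $a\circ\iota$ and $\iota\circ a$ over $S$ have the same composite with $d$. So they agree, by (8.2) and Lemma 4.3.

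Put $M=K/\iota(T)$. For $a\in T$ and $b\in K$, the quasi-ideal identity gives
$$ab=d(\iota a)\,b=d(b)\,\iota(a)\in\iota(T).$$
So $M$ is a quasi-ideal in $W^{\rm perf}/T=W$, and $W/M=W^{\rm perf}/K=\mathcal R^{\rm cl}$.

The map $W\to\mathcal R^{\rm cl}$ is $G$-equivariant, so it gives a graded map $D\to\mathcal O(W)$. On each fibre the image of $x$ is nonzero, as it takes the value $1$ at $1$. By Lemma 4.1, $\mathcal O(M)=\Lambda\otimes_D\mathcal O(W)$ is weightwise finite projective. Its weight one part is ${\rm cofib}(D_1\to\Lambda a_0)$. This has rank one, because $D_1$ has Euler characteristic zero. ∎

**Proposition 8.3.** *After shrinking around $\mathfrak p$, there are a faithfully flat $\Lambda$-algebra $\Lambda'$ and a quasi-compact open $\mathcal U\subset{\rm Spec}\,\Lambda'$, containing all points above $\mathfrak p$, over which $M\to W$ is a filtered Cartier–Witt divisor.*

*Proof.* Shrink so that $\mathcal O(M)_1$ is free. By (4.4), there is a graded homomorphism $j:\mathbf G_a^\sharp\to M$ which is an isomorphism on functions of weight one.

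A point $a\in W(S)$ acts on $\mathcal O(M)_1\otimes S$ by a scalar. As a function of $a$, this scalar has weight one and equals $1$ at $a=1$. So it is $a_0$. The same holds for $\mathbf G_a^\sharp$, so (4.4) shows that $j$ is $W$-linear.

Let $\Lambda'=\Lambda\otimes_DB$, where now $D\to\Lambda$ is the point $p\in\mathcal R(\Lambda)$. This is faithfully flat over $\Lambda$ by Lemma 4.1(2). Over $\Lambda'$, the point $p$ is identified with the image of a Teichmüller element. Thus there are $z\in\Lambda'$ and $m\in M(\Lambda')$ with
$$d(m)=p-[z].$$
At a field-valued point of $\Lambda'$, the ring map $x:\mathcal R^{\rm cl}\to\mathbf G_a$ sends $p$ to $0$ and $[z]$ to a power of $z$. So $z$ is nilpotent.

By (4.4), there are $u,t\in\Lambda'$ such that $gm=j(ug)$ and $d(j(g))=tg$ for $g\in\mathbf G_a^\sharp\subset W$. We obtain a $W$-linear map
$$f:M_u\to M,\qquad(a,g)\mapsto am+j(g).$$
On the quotients $F_*W$, the composite $df:M_u\to W$ induces multiplication by $p-[z^p]$. This is a Cartier–Witt divisor, so $df$ is a filtered Cartier–Witt divisor. Also, $f^*$ is bijective in weight one. This follows from the choice of $j$, since the positive weights of $\mathcal O(F_*W)$ are at least $p$.

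Let $\mathcal U$ be the locus where $f^*$ is bijective in weights $\le p$. It is a quasi-compact open set, because it is defined by finitely many maps of finite projective modules.

At a geometric point of ${\rm Spec}\,\Lambda'$, the map $f$ induces a graded ring map
$$\kappa[x]\oplus\kappa[x]\omega=H^*(W/M,\mathcal O)\longrightarrow H^*(W/M_u,\mathcal O)=\kappa[x']\oplus\kappa[x']\omega' .$$
By Proposition 5.1, $x'$ and $\omega'$ have weight $1$ or $p$. We apply Lemma 4.2 at two kinds of points.

* At a point above $\mathfrak p$, the classes $x,\omega$ have weight one, and the map is bijective in weight one. So it sends $x,\omega$ to nonzero scalar multiples of $x',\omega'$, and is an isomorphism. Hence the point lies in $\mathcal U$.
* At a point of $\mathcal U$, the map is bijective in weights $\le p$. So the lowest positive weights on the two sides agree, and generators again go to generators. Hence $f$ is an isomorphism at this point.

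Over $\mathcal U$, each weight of $f^*$ is thus a map of finite projective modules which is bijective on all residue fields. So $f$ is an isomorphism over $\mathcal U$. ∎

## 9. Proof of Theorem A

By (7.2) and Lemma 4.1(3), the natural map $E\to E_{\mathcal R^{\rm cl}}$ is an equivalence étale locally, hence globally. By (2.2), $E\mapsto\mathcal R^{\rm cl}$ therefore embeds ${\rm Coh}_{\mathbf Z}(\Lambda)$ fully faithfully in the groupoid of ring stacks. By Theorem 2.1 and Proposition 5.1, $\mathbf Z_p^{\rm Syn}(\Lambda)$ embeds fully faithfully in its image. It remains to show that every $\mathcal R^{\rm cl}$ is of the form $\mathcal X_\sigma$.

For each $s\in{\rm Spec}\,\Lambda$, Proposition 8.3 gives a quasi-compact flat $\Lambda$-scheme $\mathcal U_s$ over which this holds. We claim that its image contains a dense open subset of the closure of $s$.

In the notation of that proposition, let $J\subset\Lambda'$ define the complement of $\mathcal U$. It generates the unit ideal in the fibre at $\mathfrak p$. So $J+\mathfrak p\Lambda'$ contains a function $g\notin\mathfrak p$ coming from the étale neighbourhood. The image of $\mathcal U$ in that neighbourhood then contains $V(\mathfrak p)\cap\{g\ne0\}$. Chevalley's theorem proves the claim.

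By Noetherian induction, finitely many $\mathcal U_s$ form an fpqc cover of ${\rm Spec}\,\Lambda$. By Theorem 2.1, the corresponding points of $\mathbf Z_p^{\rm Syn}$ inherit descent data from $\mathcal R^{\rm cl}$. They descend to a point $\sigma$ with $\mathcal X_\sigma\simeq\mathcal R^{\rm cl}$. ∎

## 10. Applications

*Proof of Corollary B.* (1) The geometric points of $\mathbf Z_p^{\rm Syn}$ were listed in the proof of Proposition 5.1. The de Rham point lies in the open substack $\mathbf Z_p^\Delta$, and the Hodge point does not.

(2) Over an Artinian local ring, (K) and (P) can be checked over the residue field. So every deformation of the de Rham functor is a theory. Since $\mathbf Z_p^\Delta$ is open, Theorem A identifies these deformations with deformations of the Cartier–Witt divisor $p:W\to W$. Such a deformation is multiplication by some $\xi\in p+W(\mathfrak m)$. The generator used to write it in this way is unique up to $1+W(\mathfrak m)$.

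The prism $(\mathbf Z_p[[q-1]],([p]_q))$ gives a faithfully flat cover of $\mathbf Z_p^\Delta$ [BL1, §3.2]. The corresponding theory is prismatic cohomology relative to this prism [BL2, §7], which is $q$-de Rham cohomology [BS, §16].

(3) These theories are the points of $A^{\rm Syn}$ above $\mathbf Z_p^\Delta$, that is, the points of $A^\Delta$. For perfectoid $A$, one has $A^\Delta={\rm Spf}\,A_{\inf}(A)$ [BL2, §3]. ∎

*Proof of Theorem C.* Here $F$ again denotes the formal group law. Suppose that $\Phi$ exists and that $F$ has finite height $h\geq2$ over the residue field $k$. Put $a=p^{2h}$ and $\Lambda=k[t]/t^a$. Base changing $\Phi$ to $\Lambda$ and restricting to ${\rm Poly}_{\mathbf Z}$ gives a deformation of the de Rham functor.

By Corollary B(2), this deformation is given by a Witt vector $\xi$. Write $(\xi_0)=(t^e)$, with $1\le e\le a$. Over some faithfully flat local $\Lambda$-algebra $\Lambda'$, it becomes $q$-de Rham cohomology, and
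$$(t^e)=([p]_q)=((q-1)^{p-1})\quad\text{as ideals of }\Lambda'.$$

Let $Z$ be its value on the affine line over $\Lambda'$. We have two descriptions of $Z$ of the form
$$\Lambda'\oplus\bigoplus_{n\ge1}\big(\Lambda'\xrightarrow{\,t^{m_n}\,}\Lambda'\big),$$
with the two-term complexes in degrees $0$ and $1$. Let $v$ be the $p$-adic valuation of $n$.

* In the $F$-de Rham complex, $\langle n\rangle_F$ is a unit times $t^{p^{hv}-1}$. So $m_n=p^{hv}-1$.
* In the $q$-de Rham complex, $[n]_q$ is a unit times $(q-1)^{p^v-1}$. So $m_n=e\,(p^v-1)/(p-1)$.

The set of exponents $m_n$ lying in $[1,a-1]$ is an invariant of $Z$. Indeed, by faithful flatness, such an integer $m$ occurs exactly when $H^0(Z\otimes_\Lambda\Lambda/t^m)$ and $H^0(Z\otimes_\Lambda\Lambda/t^{m+1})$ have different images in $H^0(Z\otimes_\Lambda k)$. Hence
$$\{p^h-1,\ p^{2h}-1\}=\{e,\ e(1+p),\ e(1+p+p^2),\dots\}\cap[1,a-1].$$
Comparing least elements gives $e=p^h-1$. Since $h\ge2$, the number $e(1+p)$ then lies strictly between $p^h-1$ and $p^{2h}-1$. This is a contradiction.

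Finally let $R=W(\overline{\mathbf F}_p)$. If the height is $1$, then $F$ is isomorphic to the multiplicative law. This identifies $R[[t]]$ with $R[[q-1]]$, and $\langle n\rangle_F$ with a unit times $[n]_q$. So $q$-de Rham cohomology [BS, §16] has the required properties.

If the height is infinite, then $\langle p\rangle_F$ is divisible by $p$ and has constant term $p$. So it is a unit times $p$, and every $\langle n\rangle_F$ is a unit times $n$. Then de Rham cohomology, base changed to $R[[t]]$ and completed, has the required properties. ∎
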